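\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,times,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\de}{\mathrm{d}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{The Exact Activated Relaxation Law of the Ising $p$-Spin Model at Large $p$}
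\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Below the dynamical temperature of a mean-field spin glass, local dynamics are expected to stall at a threshold energy and to advance further only on exponential time scales.
We compute this advance for Glauber dynamics on the Ising pure $p$-spin model, started from a uniformly random configuration, when $p$ is large and the inverse temperature is any fixed multiple $b>1$ of the dynamical value $\sqrt{2\log p/p}$.
We give explicit formulas for the energy as a function of logarithmic time, from the threshold up to the equilibrium energy, and for the exponential rate of the hitting time of each energy level.
We also show that the dynamics moves from trap to trap by returning to the threshold.
The formulas differ from those of the random energy model and are not given by the usual bounds on overlap bands.
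The main new tool converts a high-energy path, of arbitrary length and shape, into a certificate of bounded complexity for which the first moment method is sharp.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Ising pure $p$-spin Hamiltonian is the random polynomial
\[
H_N(\sigma)=\frac{1}{N^{(p-1)/2}}\sum_{i_1,\dots,i_p=1}^N g_{i_1,\dots,i_p}\sigma_{i_1}\cdots\sigma_{i_p},
\qquad \sigma\in\Sigma_N=\{-1,1\}^N,
\]
with independent standard Gaussian coefficients. Its covariance is $NR(\sigma,\rho)^p$, where $R(\sigma,\rho)=\langle\sigma,\rho\rangle/N$.
Write $\sigma^i$ for $\sigma$ with spin $i$ flipped.
\textbf{Glauber dynamics} at inverse temperature $\beta$ is the continuous-time chain $(\sigma_t)$ that jumps from $\sigma$ to $\sigma^i$ at rate
\[
c(\sigma,\sigma^i)=\Upsilon\big(\beta H_N(\sigma^i)-\beta H_N(\sigma)\big).
\]
Here $\Upsilon(x)=1/(1+e^{-x})$ (heat bath) or $\Upsilon(x)=\min(1,e^x)$ (Metropolis). Throughout, $\sigma_0$ is uniform and independent of $H_N$.

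The Parisi theory tells us which states a spin glass has. In the spherical case, Huang and Sellke \cite{HS} construct an exponentially branching tree of them.
It does not tell us how the states are connected, or how long the dynamics takes to find them.
Past the dynamical transition, the energy is expected to reach a threshold quickly \cite{CK} and then to improve by rare barrier crossings, roughly as in Bouchaud's trap model \cite{Bou}.
A quantitative theory of this \textbf{activated} regime is a long-standing problem. Even the question of whether the system must return to the threshold between traps is debated \cite{RBC,SC,Riz}.

For large $p$, the predicted dynamical inverse temperature and the corresponding energy per spin are both asymptotic to
\[
E_p=\sqrt{\frac{2\log p}{p}},
\]
see \cite{FLPR,Ala}. We work on this scale, and set
\begin{equation}\label{eq:units}
f(\sigma)=\frac{H_N(\sigma)}{NE_p},\qquad
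\beta=bE_p,\qquad
L=\frac{N\log p}{2p},\qquad
d(\sigma,\rho)=\frac{2p}{N}\,\#\{i:\sigma_i\ne\rho_i\}.
\end{equation}
Thus $f$ is the energy in units of the threshold, $L$ is our unit of entropy and of logarithmic time, and $d$ is the distance on which $f$ decorrelates.
Note that $\Var f(\sigma)=1/(4L)$ and $\beta H_N=4bLf$. The dynamics favors large values of $f$.

\subsection{Main Result}

For $v\ge1$ define
\[
\Phi_\pm(v)=2\int_1^v\Big(x\pm\sqrt{x^2-1}\Big)\,\de x .
\]
Let $F_b(v)=4bv-2v^2$ be the annealed free energy of level $v$, and put
\begin{equation}\label{eq:def-T}
T_b(v)=\Phi_+(v)+F_b(v\wedge b)-F_b(1),
\qquad
V_b(s)=T_b^{-1}(s)\wedge b .
\end{equation}
For $b>1$, the function $T_b$ is an increasing bijection from $[1,\infty)$ to $[0,\infty)$.
Let $\tau_v=\inf\{t:f(\sigma_t)\ge v\}$.

In all statements the named parameters are fixed first, then $p$ is taken sufficiently large, and then $N\to\infty$.
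\textbf{With high probability} means with probability at least $1-e^{-cN}$, where $c>0$ may depend on all parameters, including $p$.
In the next two theorems the probability is over both the disorder and the dynamics.

\begin{theorem}\label{thm:main}
Fix $b,v>1$ and $s,\eps>0$. For $p$ sufficiently large, the following hold with high probability.
\begin{enumerate}[label=(\roman*)]
\item\label{it:energy} Energy relaxation: at time $t=e^{sL}$, we have $|f(\sigma_t)-V_b(s)|\le\eps$.
\item\label{it:hit} Hitting times: $\big|\frac1L\log\tau_v-T_b(v)\big|\le\eps$.
\end{enumerate}
\end{theorem}

Since $\Phi_+(v)+\Phi_-(v)=2(v^2-1)$, we have
\begin{equation}\label{eq:arrhenius}
T_b(v)=4b(v-1)-\Phi_-(v),\qquad 1\le v\le b.
\end{equation}
This is an Arrhenius law. The first term is the energy cost of going from level $v$ back to the threshold, and the second is the entropy of the ways to do so.
The next theorem shows that the trajectory is indeed trapped, and that it does go back to the threshold.

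\begin{theorem}\label{thm:traps}
Fix $b>1$, $0<s<T_b(b)$ and $\eps>0$, and let $t=e^{sL}$. There is $\Lambda=\Lambda(b,s,\eps)$ such that for $p$ sufficiently large, the following hold with high probability.
\begin{enumerate}[label=(\roman*)]
\item\label{it:stay} Trapping: $d(\sigma_{t'},\sigma_t)\le\Lambda$ for all $t'\in[t,\,t+te^{-\eps L}]$.
\item\label{it:return} Return to the threshold: $f(\sigma_{t'})\le1+\eps$ for some $t'\in[t,\,te^{\eps L}]$.
\end{enumerate}
\end{theorem}

Exponentially slow mixing from a random start in the shattered phase is stated as an open problem in \cite{KW}. In our regime it follows, with an explicit rate.

\begin{corollary}\label{cor:mixing}
Fix $b>1$ and $0<s<T_b(b)$. For $p$ sufficiently large, with high probability over $H_N$, the law of $\sigma_t$ at $t=e^{sL}$ is at total variation distance at least $1-e^{-cN}$ from the Gibbs measure.
\end{corollary}

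\begin{remark}\label{rmk:bands}
Barriers are usually bounded by examining the band of configurations at a fixed overlap with a given state, following Franz and Parisi \cite{FP}.
Given $f(\sigma)=v$, the first moment bound on the largest energy at distance $r$ from $\sigma$ is, for large $p$,
\[
ve^{-r}+\sqrt{r(1-e^{-2r})/2}.
\]
Its minimum over $r$ is $v-\Theta((v-1)^{3/2})$ as $v\downarrow1$, whereas \eqref{eq:arrhenius} is linear in $v-1$.
To get the right answer one must use the fact that the points visited on successive bands are joined by a path.
The random energy model gives $4bv$ in place of \eqref{eq:arrhenius}, which is correct only to leading order as $v\to\infty$.
\end{remark}

\begin{remark}
Our results identify exponents, up to errors that vanish as $p\to\infty$ with $b$ fixed.
We do not obtain exact exponents at a fixed $p$, or for the spherical model.
We also do not prove an upper bound on the mixing time.
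\end{remark}

\subsection{Previous Approaches to Activated Dynamics}

The trap picture was first confirmed for the random energy model \cite{BBG}.
It was extended to $p$-spin Hamiltonians in \cite{BBC,BG,BAG}, and recently to a log-correlated model in \cite{CLMS}.
The $p$-spin results concern random hopping dynamics. This is a time change of simple random walk, so its trajectory ignores the landscape.
For Metropolis dynamics, whose trajectory does depend on the landscape, aging was proved in \cite{CW,Gay} in the case of independent energies.

For Glauber dynamics of the $p$-spin model, exponential lower bounds on the mixing time from a worst-case start appear in \cite{BJ,KW}.
Shattering of the Gibbs measure at large $p$ was proved in \cite{GJK}, and down to $\beta=(1+\eps)E_p$ by El Alaoui \cite{Ala}, which is the work closest to ours.
These results exhibit bottlenecks. They do not give the height of the barriers, or say which of them a randomly started chain meets.
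In the spherical model, Sellke \cite{Sel} proved that low temperature Langevin dynamics reaches the threshold energy and does not pass it in dimension-free time.

We borrow several ideas.
Counting a small family of rare certificates along a path is how Addario-Berry and Maillard \cite{AM} prove hardness in the continuous random energy model. There the state space is a tree, so the shape of a path is not an issue.
In Section~\ref{sec:ramps} we use a second moment estimate that loses a small exponential factor, and repair the loss by Gaussian concentration, as is done in \cite{HS}.
The passage from paths to Dirichlet forms is the flow method of \cite{DS,Sin}.

\section{The Landscape Near the Threshold}

For $x\subseteq[N]$, let $\sigma^x$ be $\sigma$ with the spins in $x$ flipped. The \textbf{length} of $x$ is $\ell(x)=2p|x|/N$.
We write $o(1)$ for a quantity that vanishes as $N\to\infty$ and then $p\to\infty$, with the other parameters fixed.
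Uniformly over bounded distances and lengths,
\begin{gather}
4L\Cov(f(\sigma),f(\rho))=\big(1-d(\sigma,\rho)/p\big)^p=e^{-d(\sigma,\rho)}+O(1/p),\label{eq:cov}\\
\#\{x:\ell(x)\le r\}=e^{(r+o(1))L},\qquad 2^{|x|}=e^{o(1)L}.\label{eq:count}
\end{gather}
So choosing new coordinates costs one unit of entropy per unit length, while choosing a subset of old coordinates is free.

An event is \textbf{negligible} if, for every $K$, its probability is at most $e^{-KL}$ once $p$ and then $N$ are large enough.
By \eqref{eq:count}, this property survives a union bound over a ball of bounded radius.
A single flip changes $f$ by a Gaussian of variance $O_p(N^{-2})$, so with high probability
\begin{equation}\label{eq:flip}
\max_{\sigma,i}|f(\sigma^i)-f(\sigma)|\le N^{-1/3}.
\end{equation}

We use the unnormalized Gibbs measure $\pi(\sigma)=2^{-N}e^{4bLf(\sigma)}$. With $\cL$ the generator, the Dirichlet form is
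\[
\cE(h)=\langle h,-\cL h\rangle_\pi=\sum_{\{\sigma,\rho\}\text{ edge}}\pi(\sigma)c(\sigma,\rho)\big(h(\sigma)-h(\rho)\big)^2 .
\]

\begin{definition}
The \textbf{valley} $\cC_\delta(\sigma)$ is the connected component of $\sigma$ in $\{f\ge1+3\delta\}\subseteq\Sigma_N$. It is empty if $f(\sigma)<1+3\delta$.
\end{definition}

\subsection{Proof Outline for Theorem~\ref{thm:main}}

\paragraph{Reaching the Threshold}
The dynamics arrives just below level $1$ by time $N$. On the exponential scale, its position is then uniform on that level.

\paragraph{Few Points Lead Upward}
At most a fraction $e^{-\Phi_+(v)L}$ of the points just above the threshold lie in a valley that reaches level $v$.
The path witnessing this may be exponentially long, and may flip and unflip spins in any pattern, so there is no direct union bound.
We replace it by a \emph{ladder}, a bounded list of moves each of which flips previously unused coordinates.
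The moves need not form a path, but every break in the list restarts at the threshold, so no energy is gained for free.

\paragraph{Enough Points Lead Upward}
Just below the threshold one can walk at nearly constant energy in exponentially many directions.
From almost every starting point, a fraction $e^{-\Phi_+(v)L}$ of these walks end at the foot of a \emph{ramp}, a subcube on which the energy rises like $\cosh$ of the distance.
This gives a flow from the threshold to a nearly uniform measure on level $v$.

\paragraph{Matching the Bounds}
The flow forces the $L^2(\pi)$ norm of the density of $\sigma_t$ to decay at a definite rate, so the energy must rise.
The same decay bounds the flux into the entrances of higher valleys, so the energy cannot rise faster.

\subsection{The Three Main Estimates}

Fix $b>1$. We prove the following propositions in Sections~\ref{sec:quench}, \ref{sec:ladders} and \ref{sec:ramps} respectively.

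\begin{proposition}\label{prop:quench}
For all sufficiently small $\delta>0$, with high probability over $H_N$, there is a measure $\mu$ of mass at least $1-e^{-cN}$, supported on
\[
S_\delta=\{1-\delta\le f\le1-\delta+N^{-1/3}\},
\]
such that for all $\sigma$,
\[
\mu(\sigma)\le\bbP\big(\tau_{1-\delta}\le N,\ \sigma_{\tau_{1-\delta}}=\sigma\,\big|\,H_N\big),
\qquad
\mu(\sigma)\le2^{-N}e^{(2+2\delta)L}.
\]
\end{proposition}

\begin{proposition}\label{prop:valleys}
Fix $\sigma\in\Sigma_N$.
\begin{enumerate}[label=(\alph*)]
\item\label{it:high} For $v>1$, $\eps>0$ and all sufficiently small $\delta>0$,
\[
\bbP\big(f(\rho)\ge v\text{ for some }\rho\in\cC_\delta(\sigma)\big)\le e^{-(2+\Phi_+(v)-\eps)L}.
\]
\item\label{it:wide} For $\delta\in(0,1)$ and $K>0$, there is $\Lambda$ such that
\[
\bbP\big(d(\sigma,\rho)>\Lambda\text{ for some }\rho\in\cC_\delta(\sigma)\big)\le e^{-KL}.
\]
\end{enumerate}
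\end{proposition}

\begin{proposition}\label{prop:flow}
Fix $v>1$ and $\eps>0$. Let $\delta>0$ be sufficiently small and let $\mu$ be as in Proposition~\ref{prop:quench}.
With high probability there is $G\subseteq S_\delta$ with $\mu(G^c)\le e^{-cN}$ and the following property.
For every measure $\mu'\le\mu|_G$ there is a measure $\nu$ of the same mass, supported on $\{|f-v|\le\eps\}$, such that
\[
\nu\le e^{-(F_b(v)-\eps)L}\,\pi,
\qquad
|\mu'(h)-\nu(h)|^2\le e^{(\Phi_+(v)-F_b(1)+\eps)L}\,\cE(h)\quad\text{for all }h:\Sigma_N\to\bbR.
\]
\end{proposition}

\subsection{Preliminary Estimates on Local Fields}

The \textbf{slope} of $f$ in direction $i$ is $D_i(\sigma)=\frac{N}{2p}\big(f(\sigma^i)-f(\sigma)\big)$.

\begin{lemma}\label{lem:slopes}
Fix $\sigma$ and $\gamma>0$. On an extension of the probability space there are i.i.d.\ centered Gaussians $\xi_1,\dots,\xi_N$ of variance $1/(2\log p)$, and a random variable $\tilde f$, such that outside a negligible event
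\[
|\tilde f-f(\sigma)|\le\gamma,\qquad \max_i|D_i(\sigma)-(\xi_i-\tilde f)|\le N^{-1/4}.
\]
\end{lemma}

\begin{proof}
Let $u_i=\frac N{2p}\big(f(\sigma^i)-(1-2/N)^pf(\sigma)\big)$, so that $D_i=u_i-(1+O_p(1/N))f(\sigma)$.
The $u_i$ are exchangeable centered Gaussians. They are nonpositively correlated because $1-4/N\le(1-2/N)^2$, and
\[
\Var u_1-\Cov(u_1,u_2)=\frac{N^2}{16p^2L}\big(1-(1-4/N)^p\big)=\frac{1+O_p(1/N)}{2\log p}.
\]
Hence we may write $u_i=(1+O_p(1/N))(\xi_i-\lambda\bar\xi)$, where $\lambda\in[0,1]$ and $\bar\xi$ is the average of the $\xi_i$.
Put $\tilde f=f(\sigma)+\lambda\bar\xi$. The events $|\bar\xi|>\gamma$ and $\max_i|\xi_i|+|f(\sigma)|>N^{2/3}$ are negligible.
\end{proof}

\begin{definition}
For $\gamma\in(0,1)$, a point $\sigma$ is \textbf{$\gamma$-regular} if the following hold.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R1} For each $a\in[0,1]$, at most $Np^{-a^2+\gamma}$ indices $i$ have $D_i(\sigma)+f(\sigma)\ge a$.
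\item\label{R2} If $f(\sigma)\in[0,1-\gamma]$, at least $Np^{-f(\sigma)^2-\gamma}$ indices $i\le N/2$ have $|D_i(\sigma)|\le\gamma$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:regular}
The event that a given $\sigma$ is not $\gamma$-regular is negligible.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:slopes} we may assume $|D_i+f-\xi_i|\le\gamma/5$ for all $i$. Let $a'$ range over $[0,1]\cap\frac\gamma{10}\mathbb Z$.

Since $\bbP(\xi_i\ge a')\le p^{-a'^2}$, a Chernoff bound gives $\#\{i:\xi_i\ge a'\}\le Np^{-a'^2+0.4\gamma}$ except with probability $\exp(-Np^{-1+0.4\gamma})$.
Taking $a'\in[a-0.3\gamma,a-0.2\gamma]$ proves \ref{R1} for $a\ge0.3\gamma$. For smaller $a$ it is trivial.

If $a'\le1-\gamma$, the number of $i\le N/2$ with $\xi_i\in[a',a'+\gamma/10]$ is binomial with mean $Np^{-a'^2-o(1)}\ge Np^{-1+\gamma}$.
It is at least half its mean except with probability $\exp(-Np^{-1+\gamma}/8)$.
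Taking $a'\le f(\sigma)<a'+\gamma/10$ proves \ref{R2}.
All the exceptional events are negligible because $Np^{-1+0.4\gamma}/L\to\infty$.
\end{proof}

\section{The Initial Quench via a Supersolution}\label{sec:quench}

In this section we prove Proposition~\ref{prop:quench}. Take $\delta$ small, and in particular $4+2\delta\le4b$. Let
\[
U=\{-\delta\le f<1-\delta\},\qquad \psi(v)=2v^2+5\delta v+3\delta^2 .
\]
On $[-\delta,1-\delta]$, the function $\psi$ increases from $0$ to $2+\delta$, and $\delta\le\psi'\le4b-\delta$.
We will show that $e^{L\psi(f)}$ is a supersolution of the forward equation at almost every point of $U$.

Put $y_i(\sigma)=L(f(\sigma^i)-f(\sigma))=D_i(\sigma)\log p$. For $\delta\le\alpha\le4b-\delta$ let
\[
\varphi_\alpha(y)=e^{\alpha y}\Upsilon(-4by)-\Upsilon(4by)=k(y)\big(e^{(\alpha-2b)y}-e^{2by}\big),
\]
where $k(y)=e^{-2by}\Upsilon(4by)$ is positive and even.
This function is Lipschitz in $(\alpha,y)$, and $|\varphi_\alpha(y)|\le\min(1,e^{\alpha y})$.
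Call $\sigma$ \textbf{bad} if $\sigma\in U$ and $\sum_i\varphi_{\psi'(f(\sigma))}(y_i(\sigma))>-2N/p$.

\begin{lemma}\label{lem:bad}
The event that a given $\sigma$ is bad is negligible.
\end{lemma}

\begin{proof}
Fix $a\in[-2\delta,1-\delta/2]$ and $4a_++\delta\le\alpha\le4b-\delta$. With $\xi_i$ as in Lemma~\ref{lem:slopes}, the variable $Y_i=(\xi_i-a)\log p$ has density $p^{-a^2}e^{-2ay}\phi(y)$, where $\phi$ is the centered Gaussian density of variance $\frac12\log p$. Since $k$ and $\phi$ are even,
\[
\bbE\varphi_\alpha(Y_i)=p^{-a^2}\int k(y)\Big(\cosh\big((\alpha-2b-2a)y\big)-\cosh\big((2b-2a)y\big)\Big)\phi(y)\,\de y .
\]
As $|\alpha-2b-2a|\le2b-2a-\delta$, the integrand is nonpositive. Restricting to $|y|\le1$ gives
\[
\bbE\varphi_\alpha(Y_i)\le-c_0\,p^{-a^2}/\sqrt{\log p}\le-6/p,\qquad c_0=c_0(b,\delta)>0 .
\]
Also $\bbE\varphi_\alpha(Y_i)^2\le\bbE|\varphi_\alpha(Y_i)|\le p^{-a_+^2}$, because $|\varphi_\alpha(y)|\le e^{2a_+y}$.
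Bernstein's inequality now gives
\[
\bbP\Big(\sum_i\varphi_\alpha(Y_i)>-3N/p\Big)\le\exp\big(-c_1Np^{-2a^2+a_+^2}/\log p\big)\le\exp\big(-Np^{-1+\delta/2}\big).
\]
Take a union bound over a $1/N$-net of pairs $(a,\alpha)$, and apply Lemma~\ref{lem:slopes} with $\gamma=\delta/2$.
When $\sigma\in U$, the pair $(\tilde f,\psi'(f(\sigma)))$ lies in the allowed range, and the approximation errors add up to $O_p(N^{3/4})$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quench}]
With high probability \eqref{eq:flip} holds, the fraction of bad points is at most $e^{-4L}$, and the fraction of points with $|f|>\delta$ is at most $e^{-\delta^2L}$. We work on this event.

Let $U'$ be $U$ with the bad points removed, and let $\bar\rho=2^{-N}e^{L\psi(f)}$. If $\sigma,\sigma^i\in U$ and $\alpha=\psi'(f(\sigma))$, then
\[
\frac{\bar\rho(\sigma^i)}{\bar\rho(\sigma)}\,c(\sigma^i,\sigma)=e^{\alpha y_i+2y_i^2/L}\,\Upsilon(-4by_i)\le e^{\alpha y_i}\Upsilon(-4by_i)+\frac1p
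\]
for large $N$. This is clear when $|y_i|\le N^{1/4}$. Otherwise the left side is at most $e^{-\delta|y_i|}$, by the bounds on $\psi'$. Hence for $\sigma\in U'$,
\[
\sum_{i:\,\sigma^i\in U'}\bar\rho(\sigma^i)c(\sigma^i,\sigma)-\bar\rho(\sigma)\sum_ic(\sigma,\sigma^i)\le-\frac Np\,\bar\rho(\sigma).
\]
Let $\rho_t$ be the law of the chain killed on leaving $U'$. Since $\rho_0\le\bar\rho$ on $U'$, the comparison principle gives $\rho_t\le e^{-Nt/p}\bar\rho$.
So the chain leaves $U'$ by time $N$, except with probability $e^{3L-N^2/p}$.
Integrating in time, the probability that it leaves by a jump to $\sigma$ is at most
\[
p\max_{i:\,\sigma^i\in U'}\bar\rho(\sigma^i)\le2^{-N}e^{(2+2\delta)L}.
\]
If $f(\sigma)<-\delta$, the left side is at most $2^{-N}e^{o(1)L}$ by \eqref{eq:flip}.
It is therefore exponentially unlikely that the chain starts outside $U'$, exits at a bad point, or exits below $-\delta$.
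Let $\mu$ be the law of the exit point, restricted to the event that the chain starts in $U'$ and exits into $\{f\ge1-\delta\}$ by time $N$. By \eqref{eq:flip} it is supported on $S_\delta$.
\end{proof}

\section{Valleys via Ladders}\label{sec:ladders}

In this section we prove Proposition~\ref{prop:valleys}. We fix $\sigma$ and write $f(x)$ for $f(\sigma^x)$.

Fix $\delta\in(0,1)$ and $K>0$, and let $\Lambda=(K+1)/\delta$.
We have $\Var(f(x)-f(y))\le\ell(x\triangle y)/(2L)$. By \eqref{eq:count} and a union bound, there is $C=C(\delta,K)\ge1$ such that for each fixed $\eta\in(0,1)$, with probability at least $1-e^{-(K+1)L}$,
\begin{equation}\label{eq:modulus}
|f(x)|\le C,\quad |f(x)-f(y)|\le C\sqrt\eta
\qquad\text{whenever }\ell(x),\ell(y)\le\Lambda+1,\ \ell(x\triangle y)\le\eta .
\end{equation}
Choose two scales $0<\eta_0<\eta_1<1$ such that, with $\omega=C\sqrt{\eta_0}$,
\begin{equation}\label{eq:scales}
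8C^2\sqrt{\eta_1}\le\delta/2,\qquad 4C\omega\le\delta\eta_1/4 .
\end{equation}
Let $m_i=\lfloor\eta_iN/2p\rfloor$ for $i=0,1$, and let $\Omega$ be the event that \eqref{eq:modulus} holds at both scales.

\subsection{From Paths to Ladders}

\begin{definition}
A \textbf{frame} is a sequence $(y_j,B_j)_{1\le j\le n}$, possibly empty, of pairs of subsets of $[N]$, with the following properties.
The blocks $B_j$ are disjoint and satisfy $m_0\le|B_j|\le m_1$.
With $A_j=B_1\cup\dots\cup B_j$, we have $y_j\subseteq A_{j-1}$.
Finally the \textbf{length} $\ell(A_n)$ is at most $\Lambda+1$.
We put $z_j=y_j\cup B_j$ and $z_0=A_0=\emptyset$, and call $z_n$ the \textbf{top}.

A frame is a \textbf{ladder} if for each $1\le j\le n$:
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} either $y_j=z_{j-1}$, or $f(y_j)\le1+2\delta$;
\item\label{L2} either $f(z_j)\ge1+2\delta$, or else $|B_j|=m_1$ and $f(z_j)\ge1+2\delta-\omega$.
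\end{enumerate}
\end{definition}

Any initial segment of a ladder is a ladder. The next lemma lets a ladder follow a moving point.
We project the point onto the sets $A_j$, cut the ladder at the last index where the projection is low, and climb along the projection from there.

\begin{lemma}\label{lem:rebuild}
Assume $\Omega$. Consider a ladder of length at most $\Lambda$, and a set $z$ with $|z\setminus A_n|\le m_0$ and $f(z)\ge1+3\delta$.
Then there is a ladder whose top $z'$ satisfies $z'\subseteq z$ and $|z\setminus z'|<m_0$.
\end{lemma}

\begin{proof}
Let $x_j=z\cap A_j$ for $0\le j\le n$, and $x_{n+1}=z$. These sets increase, by at most $m_1$ elements at each step.
Let $k$ be the largest index with $f(x_k)\le1+2\delta$, or $k=0$ if there is none.
Then $k\le n$, and $f(x_j)>1+2\delta$ for all $j>k$.
Refine $x_k\subseteq\dots\subseteq x_{n+1}$ to a chain of sets that adds one element at a time.

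Keep the first $k$ pairs of the ladder, and set $w=x_k$. While $|z\setminus w|\ge m_0$, do the following.
Let $j$ be the least index with $|x_j|\ge|w|+m_0$, so that $j>k$ and $|x_j|<|w|+m_0+m_1$.
If $|x_j|\le|w|+m_1$, let $w'=x_j$. Otherwise let $w'$ be the member of the chain of size $|w|+m_1$.
Append the pair $(w,w'\setminus w)$, and replace $w$ by $w'$.

The new blocks are disjoint subsets of $z\setminus A_k$, and all blocks lie in $A_n\cup z$. So the result is a frame.
Condition \ref{L2} holds because either $w'=x_j$, or the block has size $m_1$ and $|x_j\setminus w'|<m_0$.
Condition \ref{L1} holds for the first new pair by the choice of $k$, and for the later ones by construction.
If some pair was appended, the top is the final $w$, as required.
If not, then $|z\setminus x_k|<m_0$, so $f(x_k)\ge1+3\delta-\omega>1+2\delta$. This forces $k=0$, and the empty ladder has top $x_0=\emptyset$.
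\end{proof}

\begin{corollary}\label{cor:cover}
Assume $\Omega$, and that no ladder has length greater than $\Lambda$.
Then for every $z$ with $\sigma^z\in\cC_\delta(\sigma)$, some ladder has top $z'\subseteq z$ with $|z\setminus z'|<m_0$.
\end{corollary}

\begin{proof}
Induct along a path in $\cC_\delta(\sigma)$ from $\emptyset$ to $z$, starting with the empty ladder.
If the claim holds at one point of the path, the next point has at most $m_0$ elements outside $A_n$, and Lemma~\ref{lem:rebuild} applies.
\end{proof}

No error accumulates in this induction, so the length of the path plays no role.

\subsection{The Cost of a Ladder}

For a frame, let $\ell_j=\ell(B_j)$ and $\zeta_j=f(z_j)-e^{-\ell_j}f(y_j)$. Its \textbf{cost} is
\[
\cI=2f(\emptyset)^2+\sum_{j=1}^n\frac{\zeta_j^2}{\ell_j}.
\]

\begin{lemma}\label{lem:frames}
For fixed $u>0$, the probability that some frame has $\cI\ge\ell(A_n)+u$ is at most $e^{-(u-o(1))L}$.
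\end{lemma}

\begin{proof}
The number $n$ of blocks is at most $2(\Lambda+1)/\eta_0$.
If $x\subseteq A_{j-1}$, then $\ell(z_j\triangle x)=\ell_j+\ell(y_j\triangle x)$, so \eqref{eq:cov} gives $4L\Cov(\zeta_j,f(x))=O(1/p)$.
Similarly $4L\Var\zeta_j=1-e^{-2\ell_j}+O(1/p)\le2\ell_j+O(1/p)$.
So for a fixed frame, the Gaussian vector with entries $\sqrt{4L}\,f(\emptyset)$ and $\sqrt{2L/\ell_j}\,\zeta_j$ has bounded dimension, and its covariance is at most $1+o(1)$ times the identity.
Half its squared norm is $L\cI$. Hence
\[
\bbP(\cI\ge\ell(A_n)+u)\le e^{-(\ell(A_n)+u-o(1))L}.
\]
There are polynomially many choices of block sizes. By \eqref{eq:count}, each gives at most $e^{(\ell(A_n)+o(1))L}$ frames.
\end{proof}

Let $a=1+\delta$. For $v\ge a$ put
\[
\Psi(v)=2\int_a^v\Big(x+\sqrt{x^2-a^2}\Big)\,\de x .
\]
This function satisfies
\begin{equation}\label{eq:HJ}
x\Psi'(x)-\tfrac14\Psi'(x)^2=a^2,\qquad 0\le\Psi'(x)\le4x .
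\end{equation}

\begin{lemma}\label{lem:cost}
Assume $\Omega$ and $f(\emptyset)\ge1+3\delta$. Then every ladder satisfies
\[
\cI\ge(1+\delta)\ell(A_n)+2+\Psi(f(z_n)).
\]
\end{lemma}

\begin{proof}
By \ref{L2}, \eqref{eq:modulus} and \eqref{eq:scales}, all the values $f(y_j)$ and $f(z_j)$ lie in $[a,C]$.
Fix $j$ and let $\Delta=f(z_j)-f(y_j)$.
By the mean value theorem, $\Psi(f(z_j))-\Psi(f(y_j))=\theta\Delta$, where $\theta=\Psi'(x)\le4C$ for some $x$ between $f(y_j)$ and $f(z_j)$.
Also $\zeta_j=\Delta+\ell_j\tilde x$, where $\tilde x=f(y_j)(1-e^{-\ell_j})/\ell_j$ satisfies $|\tilde x-x|\le2C\sqrt{\eta_1}$.
Using \eqref{eq:HJ} and \eqref{eq:scales},
\[
\frac{\zeta_j^2}{\ell_j}\ge\theta\zeta_j-\frac{\theta^2\ell_j}4
\ge\theta\Delta+\ell_j\big(a^2-8C^2\sqrt{\eta_1}\big)
\ge\Psi(f(z_j))-\Psi(f(y_j))+\Big(1+\frac{3\delta}2\Big)\ell_j .
\]
For $j\ge2$, conditions \ref{L1} and \ref{L2} give
\[
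\Psi(f(z_{j-1}))-\Psi(f(y_j))\ge-4C\omega\,\mathbf 1\{|B_{j-1}|=m_1\}\ge-\frac\delta2\,\ell_{j-1}.
\]
Summing, and using $y_1=\emptyset$, we get
\[
\sum_j\zeta_j^2/\ell_j\ge(1+\delta)\ell(A_n)+\Psi(f(z_n))-\Psi(f(\emptyset)).
\]
Finally $2x^2-\Psi(x)\ge2a^2\ge2$ for $x\ge a$, because $\Psi'(x)\le4x$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:valleys}]
Both events in the proposition require $f(\emptyset)\ge1+3\delta$, so assume this.
On $\Omega$, a ladder longer than $\Lambda$ has $\cI\ge\ell(A_n)+K+1$ by Lemma~\ref{lem:cost}.
By Lemma~\ref{lem:frames}, the hypotheses of Corollary~\ref{cor:cover} therefore hold outside an event of probability $e^{-KL}$.
In that case $\cC_\delta(\sigma)$ lies within distance $\Lambda+1$ of $\sigma$. This proves \ref{it:wide}.

If in addition $\cC_\delta(\sigma)$ contains a point with $f\ge v$, then some ladder has $f(z_n)\ge v-\omega\ge v-\delta$.
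By Lemmas~\ref{lem:cost} and \ref{lem:frames}, this has probability at most $e^{-(2+\Psi(v-\delta)-o(1))L}$.
As $\delta\to0$ we have $\Psi(v-\delta)\to\Phi_+(v)$. Taking $K=3+\Phi_+(v)$ proves \ref{it:high}.
\end{proof}

\section{Ramps via the Second Moment}\label{sec:ramps}

In this section we prove Proposition~\ref{prop:flow}. Write $v=\cosh r$ with $r>0$, and let $k=\lfloor rN/2p\rfloor$. A change of variables gives
\begin{equation}\label{eq:hyperbolic}
\Phi_+(v)=\frac{2\sinh^2r}{1-e^{-2r}}-r,
\qquad
\Phi_-(\cosh s)=\int_0^s(1-e^{-2t})\,\de t .
\end{equation}

\begin{definition}
A set $x$ \textbf{$\kappa$-follows} a function $\chi$ from $\rho$ if $|f(\rho^y)-\chi(\ell(y))|\le\kappa$ for every $y\subseteq x$.
A \textbf{$\kappa$-ramp} at $\rho$ is a set of size $k$ that $\kappa$-follows $\cosh$ from $\rho$.
\end{definition}

\subsection{Counting Ramps}

The following deterministic lemma has two uses. Part \ref{it:up} turns an expected number of ramps into a probability, and part \ref{it:down} bounds the congestion of our flow.

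\begin{lemma}\label{lem:counting}
For $r,\eps>0$ there are $\kappa,\gamma>0$ such that the following holds. Suppose every point within distance $r$ of $\rho$ satisfies \ref{R1}, and let $s\le r$.
\begin{enumerate}[label=(\alph*)]
\item\label{it:up} At most $e^{\eps L}$ sets of length $s$ $\kappa$-follow $\cosh$ from $\rho$.
\item\label{it:down} At most $e^{(\Phi_-(\cosh s)+\eps)L}$ sets of length $s$ $\kappa$-follow $t\mapsto\cosh(s-t)$ from $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be the function in question, and let $q=1-\min(\chi+\chi',1)^2$.
In case \ref{it:up}, $q=0$. In case \ref{it:down}, $q(t)=1-e^{-2(s-t)}$.
So by \eqref{eq:hyperbolic} it suffices to bound the count by $\exp\big((\int_0^sq+\eps)L\big)$.
Take $\eta>0$ small, $\gamma=\eta$ and $\kappa=\eta^3$.

Suppose $x$ $\kappa$-follows $\chi$. We build up $x$ from $w=\emptyset$ in rounds of two phases.
Call $i\in x\setminus w$ \emph{poor} if $D_i(\rho^w)<\chi'(\ell(w))-\eta$.
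In the first phase, add poor elements to $w$ one at a time, until no element is poor for the current $w$.
In the second phase, add any $\lfloor\eta N/2p\rfloor$ further elements of $x$, or all that remain if there are fewer.
There are at most $2r/\eta+1$ rounds, so there are polynomially many choices for the sizes of the phases. Fix these sizes.

During a first phase, $f(\rho^w)-\chi(\ell(w))$ decreases by at least $\eta/2$ per unit length, and it stays in $[-\kappa,\kappa]$.
So the phase has length at most $4\eta^2$. By \eqref{eq:count}, all first phases together contribute a factor $e^{O(\eta)L}$ to the count.

At the start of a second phase, with $t=\ell(w)$, each remaining $i\in x$ satisfies
\[
D_i(\rho^w)+f(\rho^w)\ge\chi(t)+\chi'(t)-2\eta .
\]
By \ref{R1}, these indices lie in a set of size at most $Np^{-1+q(t)+5\eta}$ that is determined by $w$.
A second phase of length $\lambda\le\eta$ thus has at most $\exp\big((\lambda(q(t)+5\eta)+o(1))L\big)$ outcomes.
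Since $q$ is nonnegative and Lipschitz, the product over all phases is at most $\exp\big((\int_0^sq+O(\eta))L\big)$, with the implied constant depending only on $r$.
\end{proof}

\subsection{Finding Ramps}

Fix $\sigma$. By symmetry of the law of $H_N$, we may take $\sigma=(1,\dots,1)$.
We walk using the coordinates $I=\{i\le N/2\}$, and look for ramps in $J=[N]\setminus I$.
Let $P$ be the orthogonal projection of $\bbR^N$ that replaces the coordinates in $J$ by their average.
Let $\cF$ be the $\sigma$-field generated by $H_N\circ P$. It determines $f(\sigma^y)$ for all $y\subseteq I$.
For $y\subseteq I$ and $x\subseteq J$, put
\[
Z(y,x)=f(\sigma^{y\cup x})-f(P\sigma^{y\cup x}).
\]
Since $R(\rho,P\rho')=R(P\rho,P\rho')$, the process $Z$ is independent of $\cF$, and its variance is at most $1/(4L)$.
For sets of bounded length,
\[
R(P\sigma^{y\cup x},P\sigma^{y'\cup x'})=1-\frac{\ell(y\triangle y')+\ell(x)+\ell(x')}p+O(p^{-2}).
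\]
This has two consequences. First,
\begin{equation}\label{eq:covZ}
4L\Cov\big(Z(y,x),Z(y',x')\big)=e^{-\ell(y\triangle y')}\big(e^{-\ell(x\triangle x')}-e^{-\ell(x)-\ell(x')}\big)+O(1/p).
\end{equation}
Second, $f(P\sigma^{y\cup x})-e^{-\ell(x)}f(\sigma^y)$ has variance $O(1/(pL))$. Recall that $\cosh t=e^{-t}+\sinh t$.
So for any fixed $\kappa',\Lambda>0$, outside a negligible event,
\begin{equation}\label{eq:Z-to-f}
\big|f(\sigma^{y\cup x})-\cosh\ell(x)\big|\le\big|Z(y,x)-\sinh\ell(x)\big|+|f(\sigma^y)-1|+\kappa'
\end{equation}
for all $y,x$ with $\ell(y)\le\Lambda$ and $\ell(x)\le r$. Define
\[
W(y)=\min_{B\subseteq J,\ |B|=k}\ \max_{x\subseteq B}\ \big|Z(y,x)-\sinh\ell(x)\big| .
\]

\begin{lemma}\label{lem:moments}
For $\eps>0$, all sufficiently small $\kappa>0$ and all sufficiently large $r_0$, the following hold for $y,y'\subseteq I$ of bounded length.
\begin{enumerate}[label=(\alph*)]
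\item\label{it:first} $\bbP(W(y)\le\kappa)\ge e^{-(\Phi_+(v)+\eps)L}$.
\item\label{it:second} If $\ell(y\triangle y')>r_0$, then $\bbP(W(y)\le\kappa,\ W(y')\le\kappa)\le e^{-2(\Phi_+(v)-\eps)L}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The law of $Z(y,\cdot)$ does not depend on $y$, so in \ref{it:first} we take $y=\emptyset$.
Let $\cN$ be the number of $k$-sets $B\subseteq J$ with $|Z(\emptyset,x)-\sinh\ell(x)|\le\kappa$ for all $x\subseteq B$.

Fix $B$. By \eqref{eq:covZ} and \eqref{eq:hyperbolic}, the event $Z(\emptyset,B)\in[\sinh r-\kappa/4,\ \sinh r]$ has probability at least $e^{-(\Phi_+(v)+r+o(1))L}$.
For $x\subseteq B$, \eqref{eq:covZ} gives
\[
\bbE\big[Z(\emptyset,x)\,\big|\,Z(\emptyset,B)\big]=\Big(\frac{\sinh\ell(x)}{\sinh r}+o(1)\Big)Z(\emptyset,B).
\]
The conditional probability that some $Z(\emptyset,x)$ with $x\subseteq B$ differs from this mean by more than $\kappa/2$ is at most $2^{k+1}e^{-\kappa^2L/2}\le1/2$.
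There are $e^{(r+o(1))L}$ choices of $B$, so
\[
\bbE\cN\ge e^{-(\Phi_+(v)+o(1))L}.
\]

Let $D=\{|f(\sigma)-1|\le\kappa\}$. This event is independent of $\cN$ and has probability at least $e^{-3L}$.
On $D$, outside a negligible event, each set counted by $\cN$ is a $3\kappa$-ramp at $\sigma$ by \eqref{eq:Z-to-f}.
For small $\kappa$, Lemmas~\ref{lem:regular} and \ref{lem:counting}\ref{it:up} then give $\cN\le e^{\eps L/2}$, again outside a negligible event.
Since $\cN\le e^{(r+1)L}$ always, we get for any fixed $K$ that
\[
\bbP(D)\,\bbE\cN\le e^{\eps L/2}\,\bbP(D)\,\bbP(\cN\ge1)+e^{-KL}.
\]
This proves \ref{it:first}.

On the event in \ref{it:second}, there are $k$-sets $B,B'$ with $Z(y,B)+Z(y',B')\ge2(\sinh r-\kappa-o(1))$.
By \eqref{eq:covZ}, this sum has variance at most $(1-e^{-2r}+e^{-r_0}+o(1))/(2L)$. A union bound over $B,B'$ bounds the probability by
\[
\exp\Big(\Big(2r-\frac{4(\sinh r-\kappa)^2}{1-e^{-2r}+e^{-r_0}}+o(1)\Big)L\Big).
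\]
Now use \eqref{eq:hyperbolic}.
\end{proof}

\begin{lemma}\label{lem:feet}
For $\eps,\kappa>0$ there is $r_0$ such that the following holds for every fixed $\Lambda$.
Let $\lambda$ be a deterministic probability measure on $\{y\subseteq I:\ell(y)\le\Lambda\}$ with
\begin{equation}\label{eq:spread}
\lambda^{\otimes2}\big(\ell(y\triangle y')\le r_0\big)\le e^{-2\Phi_+(v)L}.
\end{equation}
Then $\lambda(W\le\kappa)\ge e^{-(\Phi_+(v)+\eps)L}$ with probability at least $1-e^{-\kappa^2L/2}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:moments} with $\eps_1=\min(\eps/2,\kappa^2/40)$, obtaining $r_0$ and a tolerance $\kappa_1\le\kappa/4$.
The variable $X=\lambda(W\le\kappa_1)$ satisfies
\[
\bbE X\ge e^{-(\Phi_+(v)+\eps_1)L},\qquad\bbE X^2\le2e^{-2(\Phi_+(v)-\eps_1)L}.
\]
Let $Q$ be the least $u$ with $\lambda(W\le u)\ge e^{-(\Phi_+(v)+\eps)L}$.
By the Paley--Zygmund inequality, $\bbP(Q\le\kappa_1)\ge e^{-5\eps_1L}$.

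The quantile $Q$ is $1$-Lipschitz in the sup norm of $Z$. By Gaussian concentration, each tail of $Q-\bbE Q$ at $u$ is at most $e^{-2u^2L}$.
The lower tail gives $\bbE Q\le\kappa_1+\sqrt{5\eps_1/2}\le\kappa/2$. The upper tail then gives $\bbP(Q>\kappa)\le e^{-\kappa^2L/2}$.
\end{proof}

\subsection{Construction of the Flow}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
We choose parameters in the following order.
Let $\eps'$ be a small multiple of $\eps/b$.
Take $\kappa\le\min(\eps',1)$ and $\gamma_0$ from Lemma~\ref{lem:counting} applied with $\eps'$.
Take $r_0$ from Lemma~\ref{lem:feet} applied with $(\eps',\kappa/2)$.
Let $\delta\le\kappa^2/100$ be small enough for Proposition~\ref{prop:quench}.
Finally take $\Lambda\ge2r_0+1$ with $\delta\Lambda/8>2\Phi_+(v)$, and $\gamma\le\min(\gamma_0,\delta/(4\Lambda))$.

\paragraph{The walk.}
Join $\rho$ to $\rho^i$ when $i\in I$ and $|D_i(\rho)|\le\gamma$. This relation is symmetric.
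From $\sigma\in S_\delta$, run simple random walk on the resulting graph for $n=\lfloor\Lambda N/2p\rfloor$ steps, staying put at isolated vertices.
Write the endpoint as $\sigma^y$, and let $\lambda_\sigma$ be the law of $y$. It is $\cF$-measurable.

Suppose all points within distance $\Lambda+2r$ of $\sigma$ are $\gamma$-regular.
Along the walk $f$ changes by at most $\gamma\Lambda\le\delta/4$, so it stays in $[1-2\delta,1-\delta/2]$.
By \ref{R2}, each step has at least $Np^{-1+\delta/2}$ choices.

Fix $y'$ with $|y'|\le n$. Call a step \emph{stale} if its coordinate lies in $y'$ or was flipped earlier.
Given the past, a step is stale with probability at most $\Lambda p^{-\delta/2}$.
If $j$ steps are stale, then $|y\setminus y'|\ge n-2j$. So $\ell(y\triangle y')\le r_0$ forces $j\ge n/4$, and
\[
\lambda_\sigma\big(\ell(y\triangle y')\le r_0\big)\le2^n\big(\Lambda p^{-\delta/2}\big)^{n/4}=e^{-(\delta\Lambda/8-o(1))L}.
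\]
Thus $\lambda_\sigma$ satisfies \eqref{eq:spread}.

\paragraph{The good set.}
Let $G$ be the set of $\sigma\in S_\delta$ with two properties: all points within distance $\Lambda+2r$ of $\sigma$ are $\gamma$-regular, and the walk from $\sigma$ ends at a point having a $\kappa$-ramp with probability at least $e^{-(\Phi_+(v)+\eps')L}$.
Apply Lemma~\ref{lem:feet} conditionally on $\cF$, together with Lemma~\ref{lem:regular} and \eqref{eq:Z-to-f} with $\kappa'=\kappa/4$. This gives
\[
\bbP(\sigma\in S_\delta\setminus G)\le e^{-2(1-\delta)^2L}\,e^{-\kappa^2L/8}+e^{-4L}.
\]
Since $\mu\le2^{-N}e^{(2+2\delta)L}$ and $6\delta<\kappa^2/8$, Markov's inequality shows that $\mu(G^c)\le e^{-cN}$ with high probability.

\paragraph{The flow.}
Given $\mu'\le\mu|_G$, define a measure on paths $(X_0,\dots,X_{n+k})$ as follows.
Draw $X_0$ from $\mu'$. Run the walk, conditioned to end at a point having a $\kappa$-ramp. Then pick one such ramp and flip its elements in increasing order.
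Let $\nu_j$ be the distribution of $X_j$, and let $\nu=\nu_{n+k}$. It is supported on $\{|f-v|\le\eps\}$.

The walk is reversible with respect to the degrees, which are at most $N$. So its $j$-step transition matrix has column sums at most $N$. Allowing for the conditioning,
\[
\nu_j\le N\,2^{-N}e^{(2+2\delta+\Phi_+(v)+\eps')L},\qquad 0\le j\le n .
\]
Now let $j>n$ and $s=2p(j-n)/N$. The set flipped between times $n$ and $j$ $\kappa$-follows $t\mapsto\cosh(s-t)$ from $X_j$.
By Lemma~\ref{lem:counting}\ref{it:down}, each value of $X_j$ arises from at most $e^{(\Phi_-(\cosh s)+\eps')L}$ values of $X_n$.

Set $s=0$ when $j\le n$. In all cases $f(X_j)\ge\cosh s-\kappa$, so
\[
\frac1L\log\max\frac{\nu_j}{\pi}\le2+\Phi_+(v)+\Phi_-(\cosh s)-4b\cosh s+\frac\eps2 .
\]
At $j=n+k$, the right side is $-F_b(v)+\eps/2+o(1)$. This is the required bound on $\nu$.
Since $\Phi_-'\le2<4b$, the right side is largest at $s=0$. Hence for all $j$,
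\[
\nu_j\le A\pi,\qquad A=e^{(\Phi_+(v)-F_b(1)+\eps/2)L}.
\]
The mass of paths that use a given edge $\{\rho,\rho'\}$ at a given step is thus at most $2A\min(\pi(\rho),\pi(\rho'))\le4A\,\pi(\rho)c(\rho,\rho')$.
The paths have at most $N$ steps, so Cauchy--Schwarz gives $|\mu'(h)-\nu(h)|^2\le4N^2A\,\cE(h)$.
\end{proof}

\section{From the Landscape to the Dynamics: Proof of Theorem~\ref{thm:main}}

We drop the subscript $b$ from $F$, $T$ and $V$.
Let $\eta>0$ be small in terms of the parameters of the statement being proved. The constant $C$ below may depend on those parameters but not on $\eta$.
Only finitely many energy levels $w>1$ will be used, among them an $\eta$-net of $(1,b]$ that contains $b$.
Choose $\delta\ll\eta$ so that Propositions~\ref{prop:quench}, \ref{prop:valleys}\ref{it:high} and \ref{prop:flow} apply at all these levels with error $\eta/2$.
Let $\mu'$ be the restriction of $\mu$ to the intersection of the resulting sets $G$.

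Let $(X_t)$ be the dynamics started from $\mu'$.
By Proposition~\ref{prop:quench} and the strong Markov property, outside an event of probability $e^{-cN}$ we may take
\begin{equation}\label{eq:shift}
\tau_{1-\delta}\le N,\qquad\sigma_{\tau_{1-\delta}+t}=X_t\quad\text{for all }t\ge0 .
\end{equation}
The \textbf{gates} to level $w$ are the points of
\[
\cG_w=\big\{\sigma:\ f(\sigma)\le1+4\delta,\ \text{ and } f(\rho)\ge w\text{ for some }\rho\in\cC_\delta(\sigma)\big\}.
\]
By \eqref{eq:flip}, the chain can enter or leave a valley that reaches level $w$ only through $\cG_w$.
Proposition~\ref{prop:valleys}\ref{it:high}, Gaussian tail bounds and Markov's inequality show that with high probability, for each fixed level in use,
\begin{equation}\label{eq:masses}
\pi(\cG_w)\le e^{(F(1)-\Phi_+(w)+\eta)L},\qquad
\pi(f\le w)\le e^{(F(w\wedge b)+\eta)L},\qquad
\pi(f\ge w)\le e^{(F(w\vee b)+\eta)L}.
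\end{equation}
The last two bounds hold for any fixed real $w$. From now on we fix a disorder for which all of these estimates hold.

\subsection{Decay of the Density}

Let $u_t$ be the density of the law of $X_t$ with respect to $\pi$, and let $\|\cdot\|$ be the norm of $L^2(\pi)$.

\begin{lemma}\label{lem:decay}
For all $t\ge0$ we have $\|u_t\|^2\le e^{-(F(1)-\eta)L}$. For all $s\ge0$ and $t\ge\frac12e^{sL}$,
\[
\|u_t\|^2\le e^{-(F(V(s))-C\eta)L}.
\]
\end{lemma}

\begin{proof}
The norm is nonincreasing in $t$, and $\|u_0\|^2\le\max u_0\le e^{(2+2\delta-4b(1-\delta))L}$. This proves the first claim.

By reversibility, $\|u_t\|^2=\mu'(u_{2t})$. By the spectral theorem, $\cE(u_{2t})\le\|u_t\|^2/t$.
Apply Proposition~\ref{prop:flow} at a level $w$ in the net, with $h=u_{2t}$. Since $\pi(u_{2t})\le1$,
\[
\|u_t\|^2\le e^{-(F(w)-\eta)L}+\|u_t\|\Big(t^{-1}e^{(\Phi_+(w)-F(1)+\eta)L}\Big)^{1/2}.
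\]
For $w\le b$ we have $\Phi_+(w)-F(1)=T(w)-F(w)$. Therefore
\[
\|u_t\|^2\le\big(2+t^{-1}e^{T(w)L}\big)\,e^{-(F(w)-\eta)L}.
\]
Take $w$ to be the largest point of the net with $w\le V(s)$. If there is none, use the first claim.
\end{proof}

The total jump rate is at most $N$. So the stationary chain visits a set $A$ within time $t'$ with $\pi$-measure at most $(1+Nt')\pi(A)$. By Cauchy--Schwarz,
\begin{equation}\label{eq:visit}
\bbP\big(X\text{ visits }A\text{ during }[t,t+t']\big)^2\le\|u_t\|^2\,(1+Nt')\,\pi(A).
\end{equation}
Define $g(s)=s-F(V(s))+F(1)$.
By \eqref{eq:def-T}, $g(T(w))=\Phi_+(w)$ for every $w\ge1$. In particular $g$ is continuous and strictly increasing.

\begin{lemma}\label{lem:gates}
Fix $w>1$ and $0<s<T(w)$. If $\eta$ is small enough, then with high probability $X$ does not visit $\cG_w$ by time $e^{sL}$.
\end{lemma}

\begin{proof}
Cover $[0,e^{sL}]$ by $[0,e^{\eta L}]$ and the intervals $[e^{j\eta L},e^{(j+1)\eta L}]$ with $1\le j\le s/\eta$.
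Apply \eqref{eq:visit}, \eqref{eq:masses} and Lemma~\ref{lem:decay} on each. The squared probability of a visit during any one interval is at most
\[
\exp\big((g(s)-\Phi_+(w)+C\eta)L\big).
\]
This is exponentially small because $g(s)<g(T(w))=\Phi_+(w)$.
\end{proof}

\subsection{Completing the Proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We begin with \ref{it:hit}. We may assume $\eps<T(v)$.
The chain must visit $\cG_v$ before it reaches level $v$. So Lemma~\ref{lem:gates} and \eqref{eq:shift} give $\tau_v\ge e^{(T(v)-\eps)L}$.

For the upper bound, let $t=e^{(T(v)+\eps/2)L}$ and $h(\sigma)=1-\bbE_\sigma e^{-\tau_v/t}$, where the expectation is over the dynamics started at $\sigma$.
Then $h=0$ on $\{f\ge v\}$, and $-\cL h=(1-h)/t$ elsewhere. Hence $\cE(h)\le\pi(f\le v)/t$.
Apply Proposition~\ref{prop:flow} at level $v+\eta$, for which $\nu(h)=0$. With \eqref{eq:masses} this gives
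\[
\mu'(h)^2\le t^{-1}e^{(\Phi_+(v)-F(1)+F(v\wedge b)+C\eta)L}=e^{-(\eps/2-C\eta)L}.
\]
The probability that $X$ has not reached level $v$ by time $t$ is at most $2\mu'(h)$. In view of \eqref{eq:shift}, this proves \ref{it:hit}.

For \ref{it:energy}, let $t=e^{sL}$. By \eqref{eq:shift}, $\sigma_t$ is visited by $X$ during $[t-N,t]$.
Apply \eqref{eq:visit} on this interval with $A=\{f\le V(s)-\eps\}$. The squared probability of a visit is at most
\[
\exp\big((F(V(s)-\eps)-F(V(s))+C\eta)L\big).
\]
This is exponentially small because $F$ is strictly increasing on $(-\infty,b]$.
If $V(s)=b$, the same argument applies to $A=\{f\ge b+\eps\}$.
If $V(s)<b$, then $T(V(s)+\eps)>s$, and \ref{it:hit} shows that level $V(s)+\eps$ has not been reached by time $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:traps}]
Let $v=V(s)\in(1,b)$, so that $s=T(v)$. We may assume $\eps<s$.

For \ref{it:stay}, choose $w\in(1,v)$ with $\Phi_+(v)-\Phi_+(w)\le\eps/2$. By Theorem~\ref{thm:main}, $f(\sigma_t)\ge w$ with high probability.
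By \eqref{eq:visit}, the squared probability that $X$ visits $\cG_w$ during $[t-N,\,t+te^{-\eps L}]$ is at most
\[
\exp\big((g(s)-\eps-\Phi_+(w)+C\eta)L\big)\le e^{-(\eps/2-C\eta)L}.
\]
So the chain stays in $\cC_\delta(\sigma_t)$ throughout $[t,t+te^{-\eps L}]$.

It remains to bound the radius of this valley. Take $\Lambda$ from Proposition~\ref{prop:valleys}\ref{it:wide} with $K=8b^2+4$.
Let $A$ be the set of $\sigma$ whose valley is not within distance $\Lambda$ of $\sigma$.
Since $\bbE e^{8bLf(\sigma)}=e^{8b^2L}$, Cauchy--Schwarz gives $\bbE\pi(A)\le e^{-2L}$. So $\pi(A)\le e^{-L}$ with high probability.
As $\|u_{t-N}\|\le1$, inequality \eqref{eq:visit} shows that $\sigma_t\notin A$ with high probability.

For \ref{it:return}, choose $w\in(v,b)$ with $T(w)<s+\eps$.
By Lemma~\ref{lem:gates}, the chain has not visited $\cG_w$ by time $t$. Hence $\tau_w>t$, and $\cC_\delta(\sigma_t)$ does not reach level $w$.
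On the other hand, $\tau_w\le te^{\eps L}$ by Theorem~\ref{thm:main}.
So at some time in $[t,te^{\eps L}]$ the chain has $f<1+3\delta\le1+\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:mixing}]
For all $t'$ we have $\frac12\le\pi(u_{t'})\le\|u_{t'}\|\,\pi(\Sigma_N)^{1/2}$. Letting $t'\to\infty$ in Lemma~\ref{lem:decay} gives $\pi(\Sigma_N)\ge e^{(F(b)-C\eta)L}$.
Fix $w\in(V(s),b)$. By \eqref{eq:masses}, the set $\{f\le w\}$ has exponentially small Gibbs measure.
By Theorem~\ref{thm:main} and Markov's inequality, with high probability over $H_N$, this set contains $\sigma_t$ with conditional probability at least $1-e^{-cN}$.
\end{proof}

\end{document}
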